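\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fullpage,hyperref}
\hypersetup{colorlinks=true,linkcolor=black}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\BP}{\mathbb P}
\newcommand{\BA}{\mathbb A}
\newcommand{\oo}{\mathscr O}
\newcommand{\bir}{\operatorname{Bir}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\up}[1]{\lceil #1\rceil}

\begin{document}
\title{Abelian $p$-groups of birational automorphisms and a rationality criterion independent of the dimension}
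\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let an abelian $p$-group with cyclic factors of orders $q_1\le\dots\le q_n$ act faithfully on a rationally connected variety of dimension $n$. We prove that the variety is rational if $\sum 1/q_i\le(1-1/p)(1/2-2/q_1)$. No relation between $p$ and $n$ is required, the condition holds whenever $\sum 1/q_i\le 1/8$, and the constant $1/2$ cannot be increased. For elementary abelian groups we find the exact threshold: for $n\ge3$, the best constant $R(n)$ in J.~Xu's rationality theorem is the largest prime not exceeding $2n$.
\end{abstract}

\tableofcontents

\section{Introduction}

The finite subgroups of $\bir(X)$ can say a great deal about a variety $X$. Prokhorov and Shramov \cite[Theorem 1.10]{ps} showed that if $X$ is rationally connected of dimension $n$ and $p$ is large compared with $n$, then finite $p$-subgroups of $\bir(X)$ are abelian of rank at most $n$. J.~Xu found that the extremal case occurs only for rational varieties.

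\begin{thm}[{\cite[Theorem 1.3]{x1}}]\label{xu}
For every $n$ there is a number $R(n)$ with the following property. Over an algebraically closed field of characteristic zero, a rationally connected $n$-fold with a faithful birational action of $(\Z/p\Z)^n$, where $p>R(n)$ is prime, is rational.
\end{thm}

The constant comes from Birkar's boundedness of Fano varieties \cite{b} and is not explicit. Moraga \cite{m1} showed that actions of $(\Z/m\Z)^n$ on Fano type $n$-folds are birationally toric when $m$ is large compared with $n$, again without an explicit bound (cf.\ \cite[\S8]{m2}). Explicit results are known for surfaces \cite{be}, and for the rank of the group \cite{x2,kz}, where they rest on the methods of Haution \cite{h}. Loginov \cite{l} has recently classified the finite abelian groups acting on rationally connected threefolds.

We say that an abelian $p$-group $G$ has \emph{type} $(q_1,\dots,q_n)$ if $G\simeq\prod\Z/q_i\Z$ with $1<q_1\le\dots\le q_n$, and we put
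$$\sigma(G)=\frac1{q_1}+\dots+\frac1{q_n}.$$
The number $n-\sigma(G)$ is the complexity of $G$ in the sense of \cite{l}.

\begin{quest}
Which abelian $p$-groups of rank $n$ force a rationally connected $n$-fold to be rational? In particular, what is the best value of $R(n)$?
\end{quest}

In the criteria of Xu and Moraga, every cyclic factor has to be large compared with $n$. Our main result removes this requirement: it is enough that $\sigma(G)$ be smaller than an absolute constant.

\begin{thm}[see Theorem \ref{general}]\label{main}
Let $X$ be a rationally connected variety of dimension $n$ over a field $k$ of characteristic zero, and let $G\subset\bir(X)$ be an abelian $p$-group of type $(q_1,\dots,q_n)$. Assume that $k$ contains a primitive $q_n$-th root of unity, and that either
\begin{equation}\label{cond}
\frac1{q_1}+\dots+\frac1{q_n}\le\Big(1-\frac1p\Big)\Big(\frac12-\frac2{q_1}\Big),
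\end{equation}
or $G\simeq(\Z/p\Z)^n$ and $p>2n$. Then $X$ is $k$-rational, and the action of $G$ is birational to a diagonal action on $\BP^n_k$.
\end{thm}

Inequality \eqref{cond} holds for every prime $p$ as soon as $\sigma(G)\le1/8$. It is satisfied in every dimension by the types $(2^4,2^5,\dots,2^{n+3})$ and $(7,7^2,\dots,7^n)$, for example. In the opposite direction we prove the following.

\begin{thm}[see Section \ref{examples}]\label{ex}
Let $p=2m-1\ge5$ be a prime. Over an algebraically closed field of characteristic zero, the $m$-fold
$$w^2=1+x_1^p+\dots+x_m^p$$
is rationally connected and not stably rational.
\end{thm}

This variety has a faithful action of $(\Z/p\Z)^m$, a group with $\sigma=\frac12+\frac1{2p}$. Hence the number $1/2$ in \eqref{cond} cannot be replaced by a larger one. Its product with $\BP^{n-m}$ is a non-rational $n$-fold with a faithful action of $(\Z/p\Z)^n$ whenever $p\le2n$. Together with Theorem \ref{main}, this gives the optimal form of Theorem \ref{xu}.

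\begin{cor}
Let $p\ge5$ be a prime. Over an algebraically closed field of characteristic zero, all rationally connected $n$-folds with a faithful birational action of $(\Z/p\Z)^n$ are rational if and only if $p>2n$. For $n\ge3$, the smallest possible $R(n)$ is the largest prime not exceeding $2n$.
\end{cor}

For groups that are not elementary, our bound is shown to be sharp only asymptotically in $p$. We do not know whether $\sigma(G)<1/2$ always suffices. To see the size of the gap, take $p\ge5$ and $G=(\Z/p\Z)^a\times(\Z/p^N\Z)^{n-a}$ with $N$ large. Then $G$ forces rationality if $p\ge2a+5$, and does not if $p\le 2a-1$, whatever $n$ is.

\medskip
\noindent\emph{Sketch of ideas.} We replace boundedness of Fano varieties by a congruence. If a $G$-sheaf is supported away from the fixed points, its Euler characteristic lies deep in a natural filtration of the group algebra $\F_p[\widehat G]$. This use of the group algebra is in the spirit of Olson's work on zero sums \cite{ol}, and its first consequence is a fixed point theorem like those of \cite{h,kz}.

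Suppose that $X$ is a $G$-Fano variety, and let $R$ be the sum of those ramification divisors which pass through a fixed point on a resolution. The divisor $K_X+R$ is pseudo-effective. If it is ample, the congruence gives a section of $2K_X+R$ vanishing to high order along a component of $R$. Combining this with induction on that component, we find that $2K_X$ is pseudo-effective, which is absurd. Each step of the induction costs roughly the reciprocal of a ramification index, and this is how $\sigma(G)$ appears. Singular fixed points are handled by plt blow-ups, as in Shokurov's theory of complements and in \cite{m1}. Thus $(X,R)$ is a log Calabi--Yau pair. A second use of the congruence produces an equivariant fibration with rationally connected fibres, and we conclude by induction on the base and the generic fibre, as in \cite{x1}.

\medskip
Throughout, $G$ is a finite abelian $p$-group, $\widehat G$ is its character group, and
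$$\beta=1-1/p.$$
Fields have characteristic zero, except for a special fibre in Section \ref{examples}, and the base field is algebraically closed until Theorem \ref{general}. We use the standard results of the minimal model program (MMP) from \cite{km,k2,bchm}. In particular, if $(Y,B)$ is $\Q$-factorial dlt and $K_Y+B$ is not pseudo-effective, an MMP with scaling ends with a Mori fibre space; and on a $\Q$-factorial variety of Fano type one can run an MMP for any divisor, ending with a semiample divisor or a Mori fibre space. A Weil $\Q$-divisor $N$ is called pseudo-effective if $N+A$ is $\Q$-linearly equivalent to an effective divisor for every ample $\Q$-divisor $A$. This property is preserved by birational push-forward.

\section{Fixed points of abelian \texorpdfstring{$p$}{p}-groups}

We begin with two facts on finite groups. The inequality for $\sigma$ is a case of \cite[Lemma 3.1]{l}.

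\begin{lem}\label{groups}
Assume that $G$ contains a group of type $(q_1,\dots,q_n)$, and let $H\subset G$ be a subgroup.

(1) If $H$ (resp.\ $G/H$) is generated by $n-d$ elements, then $G/H$ (resp.\ $H$) contains a group of type $(q_1,\dots,q_d)$.

(2) If $G$ has type $(q_1,\dots,q_n)$, $H$ is cyclic and $\rk G/H=n-1$, then $|H|\ge q_1$ and $\sigma(G/H)\le\sigma(G)-1/|H|$.
\end{lem}
\begin{proof}
(1) The assumption on $G$ means that $\rk p^jG\ge\#\{i:q_i>p^j\}$ for all $j\ge0$. Since $\rk p^j(G/H)\ge\rk p^jG-\rk H$, we get the first assertion. The second is dual to it.

(2) Let $(q_1',\dots,q'_{n-1})$ be the type of $G/H$. Then $q_i\le q_i'\le q_{i+1}$. Put $t_n=q_n$ and $t_i=t_{i+1}q_i/q_i'$. By descending induction $t_i\ge q_i$, and $t_1=|H|$. It remains to add the inequalities
$$\frac1{t_i}-\frac1{t_{i+1}}=\frac{q_i'}{t_{i+1}}\Big(\frac1{q_i}-\frac1{q_i'}\Big)\le\frac1{q_i}-\frac1{q_i'}.\qedhere$$
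\end{proof}

Write $\widehat G$ as a product of cyclic groups with generators $\alpha_i$ of orders $q_i$, and put $u_i=\alpha_i-1$. Then $\F_p[\widehat G]=\F_p[u_1,u_2,\dots]/(u_i^{q_i})$. Give $u_i$ the weight $1/q_i$. Let $\wt(x)$ be the least weight of a monomial occurring in $x$, with $\wt(0)=\infty$. All the relations have weight $1$, so
\begin{equation}\label{mult}
\wt(xy)\ge\wt(x)+\wt(y),\quad\text{with equality if }\wt(x)+\wt(y)<1.
\end{equation}
A power of $\alpha_i$ of order $d>1$ has the form $(1+u_i^{q_i/d})^c$ with $p\nmid c$. It follows that $\wt(\alpha-1)=1/d$ for every character $\alpha$ of order $d>1$. In particular, restriction to a subgroup of $G$ does not decrease weights.

For a coherent $G$-sheaf $\mathscr F$ on a projective $G$-scheme, let $\chi_G(\mathscr F)\in\F_p[\widehat G]$ be the class of $\sum(-1)^iH^i(\mathscr F)$.

\begin{lem}\label{weight}
Let $V$ be a projective $G$-scheme of dimension at most $m$, and let $d_0,\dots,d_m>1$. Assume that $G/H$ has exponent at least $d_j$ whenever $H$ is the pointwise stabilizer of a $j$-dimensional subvariety of $V$. Then every coherent $G$-sheaf $\mathscr F$ on $V$ satisfies
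$$\wt\chi_G(\mathscr F)\ge1-\sum_{j=0}^m\frac1{d_j}.$$
\end{lem}
\begin{proof}
We use induction on $m$, starting with the empty scheme for $m=-1$. By d\'evissage we may assume that $V$ is reduced of dimension $m$ and that $G$ permutes its components transitively. Let $H$ be the kernel of the action on $V$, and let $\alpha$ be a character of $G/H$ of order at least $d_m$. As $G/H$ acts generically freely, some dense invariant open subset of $V$ carries an invertible eigenfunction of character $\alpha$. On this subset $\mathscr F\otimes\alpha\simeq\mathscr F$. Hence $[\mathscr F\otimes\alpha]-[\mathscr F]$ is a combination of $G$-sheaves supported in dimension less than $m$, and
$$\wt\big((\alpha-1)\chi_G(\mathscr F)\big)\ge1-\sum_{j<m}1/d_j.$$
Since $\wt(\alpha-1)\le1/d_m$, the lemma follows from \eqref{mult}.
\end{proof}

Now let $G$ act faithfully on a function field $K$ of transcendence degree $n\ge1$. It is convenient to work on the quotient. A \emph{model} is a normal projective variety $Y$ with function field $K^G$, and $\pi:X\to Y$ denotes its normalization in $K$. A point of $Y$ is \emph{fixed} if it is the image of a $G$-fixed point of $X$. For a prime divisor $T$ on a model, let $I_T\subset G$ be its inertia group, which is cyclic, and put $r_T=|I_T|$.

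For $\alpha\in\widehat G$, let $f_\alpha\in K^*$ be an eigenfunction of character $\alpha$. A power of $f_\alpha$ lies in $K^G$, so $\dv f_\alpha$ is defined as a $\Q$-divisor on $Y$, and $\dv f_\alpha\sim_\Q0$. The least common denominator of the numbers $\ord_Tf_\alpha$ is $r_T$.

A model is \emph{good} if it is smooth and the branch locus of $\pi$ has simple normal crossings (snc). In that case $X$ has quotient singularities, and the stabilizer of $x\in X$ is generated by the groups $I_T$ with $\pi(x)\in T$. So the pointwise stabilizer of a $j$-dimensional subvariety of $X$ is generated by $n-j$ elements.

\begin{defn}
The action is \emph{pointed} if $\rk G=n$ and some good model has a fixed point. A prime divisor is then called \emph{skeletal} if it is a component of the branch locus passing through a fixed point on some good model. The sum of the skeletal divisors lying on a model $Y$ is denoted by $D_Y$.
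\end{defn}

\begin{rem}\label{flag}
Let the action be pointed, and let $y$ be a fixed point of a good model $Y$. Exactly $n$ branch components pass through $y$. Their local equations, taken in any order, define a rank $n$ valuation of $K^G$. It is totally ramified in $K$, because the $n$ inertia groups generate $G$. Its unique extension to $K$ is $G$-invariant, so its centre on any projective $G$-variety is a fixed point. This has the following consequences.

(1) The centre of a skeletal divisor on any model contains a fixed point. A good model has finitely many fixed points. If an snc divisor contains the branch locus, its skeletal components are exactly those which contain a fixed point.

(2) If $K_1\subset K$ is a $G$-stable subfield of transcendence degree $m$, the image of $G$ in $\operatorname{Aut}(K_1)$ is generated by $m$ elements, since it has a fixed point on a smooth model of $K_1$.

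(3) If $S\subset Y$ is skeletal, then $\pi^{-1}(S)$ is irreducible and $\rk G/I_S=n-1$. For $n\ge2$, the action of $G/I_S$ on $\pi^{-1}(S)$ is pointed, and $S$ is a good model for it.
\end{rem}

\begin{cor}\label{fixed}
(1) Assume that $X$ is rationally connected and that $G$ contains a group of type $(q_1,\dots,q_n)$ with $\sum1/q_i<\beta$. Then the action is pointed.

(2) Assume that the action is pointed and $Y$ is good. If the support of a coherent $G$-sheaf $\mathscr F$ on $X$ contains no fixed point, then $\wt\chi_G(\mathscr F)>\beta-\sigma(G)$.
\end{cor}
\begin{proof}
Over a good model, Lemma \ref{weight} applies to any closed invariant subscheme of $X$ without fixed points, with $d_0=p$ and $d_j=q_j$ for $j\ge1$, by Lemma \ref{groups}(1). Taking $m=n-1$ gives (2). In (1), $\chi_G(\oo_X)=1$ has weight $0$, so $X$ has a fixed point. Then $\rk G\le n$, and equality holds.
\end{proof}

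\begin{prop}\label{psef}
Assume that the action is pointed, and let $Y_0$ be a $\Q$-factorial model. Then $K_{Y_0}+D_{Y_0}$ is pseudo-effective, and every skeletal divisor has log discrepancy at most $0$ with respect to $(Y_0,D_{Y_0})$.
\end{prop}
\begin{proof}
Let $Y\to Y_0$ be a good model and $D=D_Y$. A one-dimensional stratum of $(Y,D)$ through a fixed point contains a second fixed point. Indeed, its preimage in $X$ is a non-trivial cyclic cover of $p$-power degree with a totally ramified point. The local monodromies have product $1$, so another one of them generates the Galois group.

\emph{Claim: every step of a $(K_Y+D)$-MMP is birational and is an isomorphism near the fixed points of $Y$.}

Assume that this holds up to the dlt pair $(Y',D')$. Let $f$ be the next contraction, and let $y$ be one of the fixed points. We show by induction on $\dim W$ that $f|_W$ is quasi-finite at $y$ for every stratum $W\ni y$, including $W=Y'$. By adjunction, $(K_{Y'}+D')|_W=K_W+B_W$ with $(W,B_W)$ dlt. If $W$ is a curve, $\lfloor B_W\rfloor$ contains two points. Then $\deg(K_W+B_W)\ge0$, and $W$ is not contracted.

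Let $\dim W\ge2$, and let $g:W\to Z$ be the Stein factorization of $f|_W$. As $-(K_W+B_W)$ is $g$-ample, Nadel vanishing gives $R^1g_*\oo_W(-\lfloor B_W\rfloor)=0$. Thus $\oo_Z\to g_*\oo_{\lfloor B_W\rfloor}$ is surjective. By induction, $y$ is isolated in its fibre in $\lfloor B_W\rfloor$. The local equation of $\lfloor B_W\rfloor$ lies in $\mathfrak m_y^2$, so $\oo_{Z,g(y)}\to\oo_{W,y}/\mathfrak m_y^2$ is surjective. Hence $g$ is unramified at $y$, and the claim follows.

In particular no Mori fibre space occurs, so $K_Y+D$ and its push-forward are pseudo-effective. For the second assertion, we may assume that the given skeletal divisor $S$ lies on $Y$. Run an MMP over $Y_0$ with scaling of a general ample divisor $A$. For each $\varepsilon>0$ we reach a model on which $K+D+\varepsilon A$ is nef over $Y_0$, and $S$ is not contracted, by the claim. By the negativity lemma, the log discrepancy of $S$ is at most $\varepsilon\ord_SA_0$, where $A_0$ is the image of $A$ on $Y_0$. Let $\varepsilon\to0$.
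\end{proof}

\section{Adjoint divisors on the quotient}\label{adjoint}

In this section the action is pointed, $G$ has type $(q_1,\dots,q_n)$, and $\sigma=\sigma(G)<\beta$. We do not assume that $X$ is rationally connected, since this property is lost on passing to a divisor.

\begin{defn}
An \emph{orbifold structure} on a model $Y$ assigns to each prime divisor $T\subset Y$ a positive multiple $e_T$ of $r_T$, equal to $1$ for almost all $T$. Its boundary is $\Delta=\sum(1-1/e_T)T$. A $\Q$-divisor is \emph{$e$-integral} if its coefficient at each $T$ lies in $\frac1{e_T}\Z$.
\end{defn}

\begin{lem}\label{adj}
Let $Y$ be a $\Q$-factorial model with an orbifold structure, and let $S\subset Y$ be a prime divisor with $\pi^{-1}(S)$ irreducible. Let $\Theta=\sum(1-a_T)T$, where the sum is over the $T\neq S$ with $e_T>1$, and $0<a_T\le1/2$. Assume that $(Y,S+\Theta)$ is plt. For a prime divisor $W\subset S$, let $m$ be the order of the cyclic quotient singularity of $Y$ along $W$.

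Then $W$ lies on at most one component $T$ of $\Theta$. Put $e_W=me_T$, with the convention $e_T=a_T=1$ if there is no such component. This is an orbifold structure on $S$ for the action of $G/I_S$, and $e$-integral divisors not containing $S$ restrict to $e$-integral divisors. The coefficient of $W$ in $\diff_S(\Theta)$ is $1-a_T/m$, and $\diff_S(\up\Theta)\le\up{\diff_S(\Theta)}$.
\end{lem}
\begin{proof}
By plt adjunction \cite[\S3.3, \S4.1]{k2}, the $m$-th multiple of any Weil divisor is Cartier at the generic point of $W$. Moreover the coefficient of $W$ in $\diff_S(\Theta)$ is
$$1-\frac1m+\frac1m\sum l_T(1-a_T)<1,$$
where the sum is over the components $T\supset W$, and $l_T$ is the multiplicity of $W$ in $mT|_S$. Therefore $\sum l_T\le1$. This proves everything except that $r_W$ divides $e_W$. For that, note that the eigenfunctions on $\pi^{-1}(S)$ are restrictions of eigenfunctions $f_\alpha$ with $\ord_Sf_\alpha=0$, and that $\dv f_\alpha$ is $e$-integral.
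\end{proof}

\begin{defn}
An \emph{admissible divisor} is a semiample and big $\Q$-divisor $P$ on a good model, not necessarily effective, whose support contains no fixed point. We identify $P$ with its pull-backs to higher good models, and write $P_Y$ for its push-forward to a model $Y$. A \emph{$P$-triple} $(Y,e,M)$ consists of a model, an orbifold structure, and an $e$-integral divisor $M\ge P_Y$.
\end{defn}

\begin{rem}\label{standard}
(1) Let $Q$ be a big $\Q$-divisor on a good model whose support and stable base locus contain no fixed point. Let $m$ be sufficiently divisible, and let $\nu$ be a good model resolving $|mQ|$, with fixed part $N$. Then $\nu^*Q-N/m$ is admissible.

(2) Call a $P$-triple \emph{standard} if $Y$ is good, $P$ is a divisor on $Y$, the union of the supports of $P$ and $\Delta$ is snc, $e_T=r_T$ for all skeletal $T$, and $M$ is the smallest $e$-integral divisor with $M\ge P$. Then $M$ has no skeletal component, and the coefficients of $M-P$ lie in $[0,1/e_T)$. When we run an MMP for a divisor $K_Y+B+M$, we mean the MMP for the pair $(Y,B+(M-P)+P^\circ)$, where $P^\circ\sim_\Q P$ is general and effective.

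It suffices to prove Proposition \ref{one} and Theorem \ref{all} for standard triples. Indeed, we can pass to a high good model with $e_T=r_T$ on the new divisors, decrease $M$ and the skeletal $e_T$, and push the conclusion forward.
\end{rem}

Let $P$ be admissible on a good model $Y$, and assume that its support together with the branch locus is snc. Put
$$\omega_X\langle P\rangle=\oo_X(K_X+\up{\pi^*P}),\qquad \xi_P=[\omega_X\langle P\rangle]-[\omega_X].$$
By the ramification formula, the $\alpha$-eigensheaves of $\pi_*\omega_X\langle P\rangle$ and $\pi_*\omega_X$ are
\begin{equation}\label{eigen}
\oo_Y(K_Y+\up{P+\dv f_\alpha})\quad\text{and}\quad\oo_Y(K_Y+\up{\dv f_\alpha}).
\end{equation}
The first one has no higher cohomology, by Kawamata--Viehweg vanishing. The class $\xi_P$ is a combination of $G$-sheaves supported over the support of $P$, so Corollary \ref{fixed}(2) applies to it.

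\begin{prop}\label{one}
Let $(Y,e,M)$ be a $P$-triple and $S\subset Y$ a skeletal divisor. Put $r=r_S$ and $b=\lfloor r(\beta-\sigma)\rfloor$. Then $K_Y+\Delta+M-\frac brS$ is pseudo-effective.
\end{prop}
\begin{proof}
Assume that the triple is standard and that the assertion fails. The divisor $\Theta=\Delta-\frac brS$ is effective. A $(K_Y+\Theta+M)$-MMP ends with a Mori fibre space $Y_0\to Z_0$. Let $U_0$ be its general fibre and $d=\dim U_0$. We keep the names of divisors on $U_0$. The pair $(U_0,\Theta)$ is klt, and both $-(K_{U_0}+\Theta+M)$ and $-(K_{U_0}+\Theta)$ are ample.

Let $Z$ be a smooth projective $G$-variety whose function field is the algebraic closure of $k(Z_0)$ in $K$, and let $G'$ be the kernel of the action on $Z$. Choose a good model $Y_1$ over $Y$ and $Y_0$, on which $\xi_P$ is defined, such that $g:X_1\to Z$ is a morphism. A general fibre $V$ of $g$ is a $G'$-cover of a general fibre $U$ of $Y_1\to Z_0$. Let $\mu:U\to U_0$ be the induced resolution.

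The class $\chi_{G'}(\xi_P\otimes Lg^*\oo_z)$ records the ranks of the isotypic parts of $Rg_*\xi_P$, so it does not depend on $z\in Z$. For general $z$ it is $\chi_{G'}(\xi_P|_V)$. If $z$ is the image of a fixed point of $X_1$, then $\xi_P\otimes Lg^*\oo_z$ is a combination of $G$-sheaves supported away from the fixed points. Corollary \ref{fixed}(2) therefore gives
\begin{equation}\label{deep}
\wt\chi_{G'}(\xi_P|_V)>\beta-\sigma.
\end{equation}

\emph{Claim: let $\alpha\in\widehat G$, and assume that $C=\up{\dv f_\alpha}-\dv f_\alpha$ satisfies $C\le\Theta$ on $U_0$. Then the multiplicity of $\alpha|_{G'}$ in $\chi_{G'}(\xi_P|_V)$ is $(-1)^{d+1}$ if $\alpha|_{G'}$ is trivial, and $0$ otherwise.}

We compute the Euler characteristics of the two sheaves \eqref{eigen} on $U$. The first has no higher cohomology. It has no sections either, because on $U_0$
$$\up{M+\dv f_\alpha}\le\Theta+M+\dv f_\alpha.$$
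This inequality holds along $S$ by the assumption on $C$, and elsewhere by $e$-integrality.

The second sheaf has no higher direct images under $\mu$, by relative vanishing. Put $L=\up{\dv f_\alpha}$ on $U_0$, so that $L\sim_\Q C$. Since $(U_0,C)$ is klt, the direct image is $\oo_{U_0}(K_{U_0}+L)$. This sheaf is Cohen--Macaulay \cite[Corollary 5.25]{km}, so by Serre duality its Euler characteristic is $(-1)^d\chi(U_0,-L)$. The divisor $-L-(K_{U_0}+\Theta-C)$ is ample, whence $\chi(U_0,-L)=h^0(U_0,-L)$. This number is $1$ if $C=0$ and $L\sim0$, and is $0$ otherwise. The former case means exactly that $f_\alpha|_V$ is a function on $U$, that is, that $\alpha|_{G'}$ is trivial. The claim is proved.

If $S$ induces no divisor on $U_0$, the claim applies to every $\alpha$. Then $\chi_{G'}(\xi_P|_V)=\pm1$, contrary to \eqref{deep}. Otherwise $S$ dominates $Z_0$, so $I=I_S$ is contained in $G'$. Let $\psi$ be the generator of $\widehat I$ such that $\ord_Sf_\alpha\equiv a/r\pmod\Z$ when $\alpha|_I=\psi^a$. The claim applies whenever $b<a\le r$. Hence
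$$\chi_I(\xi_P|_V)=\pm1+c_1\psi+\dots+c_b\psi^b\quad\text{in }\F_p[\psi]/(\psi-1)^r.$$
By \eqref{deep}, this element is divisible by $(\psi-1)^{b+1}$. That is impossible for a non-zero polynomial of degree at most $b<r$.
\end{proof}

The next theorem subtracts all the skeletal divisors at once, with a coefficient that does not depend on the dimension.

\begin{thm}\label{all}
Let $0<q\le q_1$, and assume that $\theta:=2/q+\sigma/\beta<1$. Let $(Y,e,M)$ be a $P$-triple, and put $R=\sum_{e_T\ge q}T/e_T$. Then
$$K_Y+\Delta+M-\Big(\frac1\theta-1\Big)R$$
is pseudo-effective.
\end{thm}
\begin{proof}
We fix $q$ and use induction on $n$. We may assume that the triple is standard.

\emph{Step 1. Assume that $P|_S$ is big for some skeletal divisor $S$ on a good model carrying $P$.} For $n=1$ we regard this as automatic. We may assume that $S\subset Y$. Put $r=r_S$ and $\theta'=\theta-1/(\beta r)$. By Lemma \ref{groups}, we have $r\ge q$, the cyclic factors of $G/I_S$ have order at least $q$, and
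$$\theta'\ge2/q+\sigma(G/I_S)/\beta.$$
Let $\rho'=1/\theta'-1$, and let $\Theta$ be obtained from $\Delta-\rho'R$ by deleting $S$. Since $1/\theta'\le q/2$, its coefficient is at least $1/2$ at every $T\ne S$ with $e_T>1$. We claim that $K_Y+S+\Theta+M$ is pseudo-effective.

If not, run an MMP for this plt pair. Suppose that $n\ge2$, and let $Y'$ be one of the models reached, with $S$ not yet contracted. Primes denote transforms on $Y'$. Lemma \ref{adj} gives an orbifold structure on $S'$, whose associated divisors $\Delta_{S'}$ and $R_{S'}$ satisfy
$$\diff_{S'}(\Theta')\ge\Delta_{S'}-\rho'R_{S'}.$$
The divisor $P|_S$ is admissible for the action of $G/I_S$. As $P$ is nef and $M'\ge P_{Y'}$, the negativity lemma shows that the pull-back of $M'$ to a common resolution is at least that of $P$. Neither contains $S$, so $M'|_{S'}\ge(P|_S)_{S'}$. Thus $(S',e,M'|_{S'})$ is a $P|_S$-triple. By induction,
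$$(K_{Y'}+S'+\Theta'+M')|_{S'}\ \text{ is pseudo-effective.}$$
So $S'$ is not covered by curves contracted in the next step. Consequently $S$ survives, and it is generically finite over the base of the final Mori fibre space $Y'\to Z$. The general fibre is then a curve $C\simeq\BP^1$ with $S'\cdot C\ge1$. This last statement also holds for $n=1$.

We have $M'\cdot C>0$, because $M'$ is big. If $(S'+\up{\Theta'})\cdot C\ge3$, then $(K_{Y'}+S'+\Theta')\cdot C\ge0$, which is a contradiction. Otherwise every horizontal component of $S'+\Theta'$ is skeletal, since $D_{Y'}\cdot C\ge2$ by Proposition \ref{psef}. Then $M'\cdot C$ is a positive integer, while $(K_{Y'}+S'+\Theta')\cdot C\ge-1$. This is again a contradiction, and the claim follows.

Put $N=K_Y+\Delta+M$. By the claim and Proposition \ref{one}, the divisors
$$N-\rho'R+\frac{1+\rho'}rS\qquad\text{and}\qquad N-\frac brS$$
are pseudo-effective. Eliminating $S$, we see that $N-\rho R$ is pseudo-effective for $\rho=b\rho'/(b+1+\rho')$. Since $2\beta r\ge q$, the number
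$$x:=r\beta(1-\theta)=r(\beta-\sigma)-2\beta r/q$$
satisfies $0<x\le b$. Also $r\beta(1-\theta')=x+1$. Therefore
$$\frac\rho{1+\rho}=\frac b{b+1}(1-\theta')\ge\frac x{x+1}(1-\theta')=1-\theta,$$
that is, $\rho\ge1/\theta-1$. This proves the theorem for all $P$-triples when $P$ is as in Step 1.

\emph{Step 2. The general case.} The divisor $\Delta-(1/\theta-1)R$ is effective. If the assertion fails, an MMP leads to a Mori fibre space $f:Y_0\to Z$ on whose fibres the divisor in the theorem is negative. Then $-K_{Y_0}$ is $f$-ample, and so is $D_{Y_0}$ by Proposition \ref{psef}.

Take a good model $\mu:Y_1\to Y_0$ carrying $P$, on which the exceptional and branch divisors together are snc. Choose an effective Cartier divisor $A$ on $Z$ that avoids the images of the fixed points of $Y_1$ and makes $D_{Y_0}+f^*A$ ample. Let $E$ be the sum of $\mu^*f^*A$ and the non-skeletal $\mu$-exceptional divisors. Then $E$ contains no fixed point and is not big, whereas $D_{Y_1}+E$ is big. After cancelling common components, we can write
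$$D'+E\sim_\Q A_1+N_1,\qquad P\sim_\Q A_2+N_2,$$
where the $A_i$ are ample, the $N_i$ are effective, $0\le D'\le D_{Y_1}$, and $D'$ and $N_1$ have no common component. As $E$ is not big, $D'\neq0$. Let $t\ge0$ be maximal with $N_2\ge tD'$. Then
$$P+tE\sim_\Q(A_2+tA_1)+(N_2-tD'+tN_1),$$
and the last term is effective and omits some component $S$ of $D'$.

Apply Remark \ref{standard}(1) to $P+tE$. We get an admissible divisor $P'\le P+tE$ which is big on $S$. Now $(Y_0,e,M_0+\up t f^*A)$ is a $P'$-triple, where $M_0$ is the transform of $M$. Step 1 for this triple contradicts the negativity on the fibres of $f$.
\end{proof}

\section{Rationality criteria}

We first treat log Fano pairs. The following terminology covers both cases of Theorem \ref{main}.

\begin{defn}
The group $G$ is \emph{$n$-large} if it contains a group of type $(q_1,\dots,q_n)$ satisfying \eqref{cond}, or if it is elementary abelian of rank at least $n$ and $p>2n$.
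\end{defn}

Let $G$ be $n$-large and $1\le d\le n$. By Lemma \ref{groups}(1), if $H$ (resp.\ $G/H$) is generated by $n-d$ elements, then $G/H$ (resp.\ $H$) is $d$-large. By Corollary \ref{fixed}(1), a faithful action of $G$ on a rationally connected $n$-fold is pointed. In that case $G$ has rank $n$, and either its own type $(q_1,\dots,q_n)$ satisfies \eqref{cond}, or $G\simeq(\Z/p\Z)^n$ with $p>2n$. In both cases
\begin{equation}\label{room}
\beta-\sigma(G)\ge1/q_1.
\end{equation}

We say that $(Y,\Delta)$ is \emph{of Fano type} if $(Y,\Delta+\Xi)$ is klt and $K_Y+\Delta+\Xi\sim_\Q0$ for some big $\Xi\ge0$. This property passes to small $\Q$-factorializations, birational contractions and general fibres. If $\Delta$ is the boundary of an orbifold structure, it implies that $X$ is of Fano type, and hence rationally connected \cite{z}.

The borderline prime $p=2n+1$ needs one more lemma.

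\begin{lem}\label{toric}
Let $Y$ be a $\Q$-factorial projective toric $n$-fold of Picard number one, and let $D$ be a reduced divisor with $n+1$ components. Assume that $p\ge2n+1$, that $(Y,\beta D)$ is klt, and that $-(K_Y+\beta D)$ is ample. Then $K_Y+D$ is not ample.
\end{lem}
\begin{proof}
Let $y_0,\dots,y_n$ be equations of the components of $D$ in the Cox ring of $Y$, which is a polynomial ring in $n+1$ variables. The pair $(\BA^{n+1},\beta\sum\dv y_i)$ is klt, since it is a cover, \'etale in codimension one, of a cone over $(Y,\beta D)$; see \cite[Lemma 3.1]{k2}.

Any $n$ of the linear parts of the $y_i$ are linearly independent. Otherwise we can choose linear coordinates so that $n$ of them involve only the first $n-1$ coordinates. Give these coordinates weight $2$ and the other two weight $1$. The klt condition for this valuation implies $\beta(2n+1)<2n$, which is false.

If all $n+1$ linear parts are independent, the classes of the $y_i$ are those of the variables, and $K_Y+D\sim0$. If not, the unique relation involves all of them. Then all the $y_i$, and at least $n$ of the variables, have the same class $\delta$. The classes of any $n$ variables generate $\operatorname{Cl}(Y)$, since the complement of the corresponding divisors is $\BA^1\times\mathbb G_m^{n-1}$. So the last variable has class $m\delta$ with $m\ge1$, and $K_Y+D\sim(1-m)\delta$.
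\end{proof}

\begin{thm}\label{fano}
Let an $n$-large group $G$ act faithfully on a function field of transcendence degree $n$. Let $Y$ be a model with an orbifold structure such that $(Y,\Delta)$ is of Fano type. If $G$ is elementary and $p=2n+1$, assume also that $e_T=r_T$ for all $T$. Then $\up\Delta=D_Y$, $K_Y+D_Y\sim_\Q0$, and $(Y,D_Y)$ is log canonical.
\end{thm}
\begin{proof}
The action is pointed, and we may assume that $Y$ is $\Q$-factorial. We use induction on $n$. The additional assumption is vacuous for the lower-dimensional actions that occur below. Write $D=D_Y$ and $\up\Delta=D+B$.

\emph{Step 1. The pair $(Y,\up\Delta)$ is log canonical at every fixed point $y$.} This is clear for $n=1$. For $n\ge2$, take a plt blow-up \cite[Lemma 1]{cx}. This is a birational morphism $g:Y'\to Y$ whose exceptional locus is a prime divisor $S=g^{-1}(y)$, such that $(Y',S+\Delta')$ is plt and $-S$ is $g$-ample. The preimage of $S$ in $X'$ is a fibre of $X'\to X$, so it is connected. It is normal, because the pulled back pair is plt. Hence it is irreducible.

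By Lemma \ref{adj}, $\Delta_S=\diff_S(\Delta')$ is the boundary of an orbifold structure for the $(n-1)$-large group $G/I_S$, and $(S,\Delta_S)$ is klt log Fano. By induction, $(S,\up{\Delta_S})$ is log canonical and $K_S+\up{\Delta_S}\sim_\Q0$. Now $\diff_S(\up{\Delta'})\le\up{\Delta_S}$. So $(Y',S+\up{\Delta'})$ is log canonical near $S$, by inversion of adjunction \cite{ka}. Write $K_{Y'}+S+\up{\Delta'}=g^*(K_Y+\up\Delta)+aS$. Then $-aS|_S$ is $\Q$-linearly equivalent to an effective divisor, so $a\ge0$. This proves the assertion.

Combining it with Proposition \ref{psef} and Remark \ref{flag}(1), we see that every skeletal divisor has log discrepancy $0$ with respect to both $(Y,D)$ and $(Y,D+B)$.

\emph{Step 2. We have $K_Y+\up\Delta\equiv0$.} This divisor is pseudo-effective by Proposition \ref{psef}. If it is not numerically trivial, an MMP for its negative ends with a Mori fibre space on whose fibres it is ample. By Remark \ref{flag}(2), a general fibre, of dimension $d$, is a model for the action of a $d$-large subgroup of $G$. So $d<n$ is excluded by induction. Replacing $Y$ by this model, to which Step 1 also applies, we may assume that $Y$ has Picard number one and that $K_Y+D+B$ and $-(K_Y+\Delta)$ are ample. Put
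$$M=K_Y+D+\sum_{T\subset B}\frac T{e_T},\qquad R_D=\sum_{T\subset D}\frac T{e_T}.$$
Then $M$ is $e$-integral. It is ample, since $K_Y+D$ is nef, and
\begin{equation}\label{small}
M\le K_Y+\Delta+R_D.
\end{equation}
Let $\mu:Y_1\to Y$ be a good model which is a log resolution of $(Y,\Delta)$. Choose the canonical divisor so that the support of $K_{Y_1}+D_{Y_1}$ avoids the fixed points. By Step 1, $P=\mu^*M$ differs from this divisor only along non-skeletal exceptional divisors and the transform of $B$. Hence $P$ is admissible, and $(Y,e,M)$ is a $P$-triple.

If \eqref{cond} holds, apply Theorem \ref{all} with $q=q_1$. Here $\theta\le1/2$, and $R\ge R_D$ by Lemma \ref{groups}(2). So $K_Y+\Delta+M-R_D$ is pseudo-effective. By \eqref{small}, so is $2(K_Y+\Delta)$, a contradiction.

Now let $G\simeq(\Z/p\Z)^n$ with $p>2n$. The divisor $D$ is non-zero, since $K_Y+D$ is nef. Let $s$ be the number of its components, and let $S$ be one of largest degree. Proposition \ref{one} and \eqref{small} give
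\begin{equation}\label{count}
\frac{p-n-1}p\deg S<\deg M<\deg R_D\le\frac sp\deg S.
\end{equation}
Thus $s\ge p-n\ge n+1$. By \cite[Theorem 1.2, Corollary 1.3]{bmsz}, if $(Y,\sum a_iT_i)$ is log canonical with nef anti-log-canonical divisor, and $Y$ is $\Q$-factorial of Picard number one, then $\sum a_i\le n+1$, and $Y$ is toric if $\sum a_i>n$. Apply this to $\beta D$ plus a small general ample divisor. We get $s\beta<n+1$, so $s=n+1$ and $p=2n+1$. Then $s\beta>n$, and $Y$ is toric.

Lemma \ref{toric} now gives $K_Y+D\equiv0$. In this case $\Delta=\beta(D+B)$ by assumption. So $M\equiv B/p$, and the ampleness of $-(K_Y+\Delta)$ says that $(p-1)\deg B<\deg D$. The first inequality in \eqref{count} yields $n<(n+1)/(2n)$, which is absurd.

\emph{Step 3.} We return to the original $Y$. As $K_Y+D$ is pseudo-effective, Step 2 gives $B=0$ and $K_Y+D\equiv0$. Since $Y$ is of Fano type, $K_Y+D\sim_\Q0$. On a good log resolution, the sum of the canonical divisor, the transform of $D$ and all exceptional divisors is pseudo-effective, by Proposition \ref{psef}. It is numerically equivalent to $\sum a_EE$, where the $a_E$ are the log discrepancies of the exceptional divisors. A pseudo-effective exceptional divisor is effective, so $(Y,D)$ is log canonical.
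\end{proof}

We can now prove Theorem \ref{main}. For the sake of the induction, we allow the group to act on the base field. Theorem \ref{main} is the case $\Gamma=G$ of the next statement. A $\Gamma$-eigenfunction is a non-zero element on which $\Gamma$ acts through a character.

\begin{thm}\label{general}
Let $K$ be the function field of a rationally connected variety of dimension $n\ge1$ over a field $k$ of characteristic zero. Let $\Gamma$ be a finite abelian $p$-group of automorphisms of $K$ preserving $k$, such that $k_0=k^\Gamma$ contains a primitive root of unity of order $\exp\Gamma$. Assume that the kernel $G$ of the action on $k$ is $n$-large. Then $K=k(f_1,\dots,f_n)$ for some $\Gamma$-eigenfunctions $f_1,\dots,f_n$.
\end{thm}
\begin{proof}
The action of $G$ is pointed over $\bar k$. We use induction on $n$.

If $n=1$, then $G$ is a cyclic group of order at least $3$ acting on a conic. It has two geometric fixed points, with distinct tangent characters $\psi^{\pm1}$. Both points are therefore defined over $k$ and preserved by $\Gamma$. So $K=k(x)$, with $c_\gamma=\gamma(x)/x\in k^*$ for all $\gamma\in\Gamma$. Extend $c|_G$ to a character $\alpha$ of $\Gamma$. Then $c/\alpha$ is a cocycle of $\operatorname{Gal}(k/k_0)$, and by Hilbert's Theorem 90 a scalar multiple of $x$ is an eigenfunction.

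Let $n\ge2$. Suppose that there is a $\Gamma$-stable field $k\subset K_1\subset K$ such that $K$ is the function field of a rationally connected $K_1$-variety of dimension $d$, with $0<d<n$. Let $G'\subset G$ be the kernel of the action on $K_1$. It is $d$-large by Remark \ref{flag}(2). Hence it has rank $d$, and $G/G'$ is $(n-d)$-large. The theorem then follows by induction, applied to $K_1/k$ and $K/K_1$. We assume that no such $K_1$ exists and derive a contradiction.

\emph{Step 1. Reduction to a log Calabi--Yau pair.} We work with models of $K^\Gamma$ over $k_0$, and run the MMP over $k_0$ (see \cite{pr}). Since $K^G=K^\Gamma\otimes_{k_0}k$, over $\bar k$ these are models in the previous sense. The set of skeletal divisors is Galois invariant. We always take $e_T=r_T$. Our assumption implies:

\smallskip
$(*)$ No model has a contraction onto a variety $Z$ with $0<\dim Z<n$ whose general fibre, with the restriction of $\Delta$, is of Fano type.
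\smallskip

\noindent Indeed, we could otherwise take for $K_1$ the algebraic closure of $k_0(Z)$ in $K$.

Take a smooth projective variety with function field $K$ on which $\Gamma$ acts regularly. Its quotient by $\Gamma$, with the boundary $\Delta$, is a $\Q$-factorial klt pair whose log canonical divisor is not pseudo-effective. By $(*)$, an MMP ends with a $\Q$-factorial klt log Fano pair $(Y,\Delta)$ of Picard number one. Put $D=D_Y$. By Theorem \ref{fano}, $D=\up\Delta$, $K_Y+D\sim_\Q0$, and $(Y,D)$ is log canonical. By Proposition \ref{psef}, all skeletal divisors are log canonical places of $(Y,D)$.

Let $\mathcal C$ be the class of $\Q$-factorial models $Y_1$ on which every divisor exceptional over $Y$ is a log canonical place of $(Y,D)$. The crepant transform $B_{Y_1}$ of $D$ on such a model is reduced and contains the branch divisor. Let $A\sim_\Q D$ be general. The crepant transform of $(1-\varepsilon)D+\varepsilon A$, for small $\varepsilon>0$, shows that $(Y_1,\Delta)$ is of Fano type. By $(*)$, no member of $\mathcal C$ has a morphism onto a variety of dimension strictly between $0$ and $n$.

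\emph{Step 2. For some $Y_1\in\mathcal C$, the number of components of $B_{Y_1}$ exceeds the Picard number.} If $D$ is reducible, take $Y_1=Y$. Assume that $D$ is irreducible.

Let $\Lambda$ be the group of $e$-integral divisors on $Y$ modulo principal divisors. It is finitely generated of rank one. We can choose each $f_\alpha$ to be a $\Gamma$-eigenfunction, and it is then unique up to $k^*\cdot(K^\Gamma)^*$. The map $\alpha\mapsto\dv f_\alpha$ embeds $\widehat G$ in $\Lambda$. Thus $\dim\Lambda/p\Lambda\ge n+1\ge3$, and the subgroup $\Lambda_0$ generated by $p\Lambda$, $K_Y+\Delta$ and $D/r_D$ is proper. Choose a prime divisor $T\neq D$ of least degree whose class is not in $\Lambda_0$.

Let $Y'\to Y$ be a good model which is a log resolution of $(Y,D+T)$. Let $T'$ be the transform of $T$, and let $E$ be the sum of the non-skeletal exceptional divisors. We claim that $T'+E$ is not big.

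Suppose that it is. Since it contains no fixed point, Remark \ref{standard}(1) gives an admissible $P\le T'+E$. Pass to a good model on which $\xi_P$ is defined, and let $m_\alpha$ be the dimension of the $\alpha$-eigenspace of $H^0(\omega_X\langle P\rangle)$. As $X$ is rationally connected, $\chi_G(\xi_P)=\sum m_\alpha\alpha-(-1)^n$. By Corollary \ref{fixed}(2) and \eqref{room}, this element has weight greater than $1/q_1$. So it has no constant or linear term in the $u_i$, which means that
\begin{equation}\label{moments}
\sum m_\alpha\equiv(-1)^n\pmod p,\qquad\prod\alpha^{m_\alpha}\in\widehat G^{\,p}.
\end{equation}
If $m_\alpha\ne0$, then $K_Y+T+\up{\dv f_\alpha}$ has a non-zero section, by \eqref{eigen}. Hence the class
$$\lambda_\alpha=K_Y+\Delta+T+\dv f_\alpha\in\Lambda$$
contains an effective $e$-integral divisor. Its degree is less than $\deg T$, so $\lambda_\alpha\in\Lambda_0$ by the choice of $T$. Thus $\sum m_\alpha\lambda_\alpha\in\Lambda_0$, and \eqref{moments} gives $T\in\Lambda_0$. This contradiction proves the claim.

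By \cite[Corollary 1.4.3]{bchm}, applied to $(Y,(1-\varepsilon)D)$, there is a model $\widetilde Y\to Y$ in $\mathcal C$ which extracts exactly the skeletal exceptional divisors of $Y'\to Y$. Its Picard number equals the number of components of $B_{\widetilde Y}$. The map $Y'\dashrightarrow\widetilde Y$ is a birational contraction which contracts only $E$. So the transform $\widetilde T$ of $T$ is not big. A $\widetilde T$-MMP ends with a model $Y_1\in\mathcal C$ on which the transform of $\widetilde T$ is semiample and not big. By Step 1 it is zero. Thus $\widetilde T$, and no other divisor, has been contracted, and $Y_1$ is as required.

\emph{Step 3. A fibration.} By Step 2, there is a non-constant $h\in K^\Gamma$ whose divisor on $Y_1$ is supported on $B_{Y_1}$. Take a log resolution $W$ of $(Y_1,B_{Y_1})$ on which $h$ is a morphism to $\BP^1$. Give $W$ the boundary formed by the transform of $B_{Y_1}$ and all exceptional divisors. An MMP over $Y_1$ produces a dlt modification $(Y_2,B_{Y_2})$, with $Y_2\in\mathcal C$.

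The divisor of $h$ on $Y_2$ is supported on $B_{Y_2}$. If a zero and a pole of $h$ met, a component of their intersection would be a log canonical centre. Discrepancies increase strictly over the locus modified by an MMP, so $Y_2$ is isomorphic to $W$ at the generic point of such a centre. But on $W$ the zeros and poles of $h$ are disjoint. Hence $h:Y_2\to\BP^1$ is a morphism, which contradicts Step 1.
\end{proof}

\section{Non-rational examples}\label{examples}

In this section we prove Theorem \ref{ex}. The method is Koll\'ar's degeneration to inseparable covers \cite[V.5]{k1}, combined with the specialization argument of Voisin \cite{v} and Colliot-Th\'el\`ene--Pirutka \cite{ctp}, as in Totaro's paper \cite{t}. It is usually applied to very general members of a family. To reach one particular variety, we use a change of variables of the kind familiar from the reduction of Fermat curves \cite{cm}. For $p=5$, non-rationality also follows from the rigidity theorem of Cheltsov and Park \cite{cp}.

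We need two known results.

\begin{thm}[{\cite[Th\'eor\`eme 1.14]{ctp}, \cite[Lemma 2.2]{t}}]\label{spec}
Let $\mathcal X$ be a flat projective scheme with geometrically integral fibres over a discrete valuation ring of characteristic zero with algebraically closed residue field. Assume that the special fibre has a universally $\mathrm{CH}_0$-trivial projective resolution carrying a non-zero regular $i$-form for some $i>0$. Then the geometric generic fibre is not stably rational.
\end{thm}

\begin{thm}[{\cite[V.5]{k1}, \cite[\S3.1, Proposition 4.1]{ok}; see also \cite{ctp2}}]\label{cover}
Let $Z$ be a smooth variety of dimension $m\ge3$ over an algebraically closed field of characteristic $p>2$. Let $L$ be a line bundle, and let $s\in H^0(Z,L^p)$ have only non-degenerate critical points. Then the cover $z^p=s$ has a universally $\mathrm{CH}_0$-trivial resolution, obtained by blowing up points, on which the pull-back of $\omega_Z\otimes L^p$ embeds in $\Omega^{m-1}$.
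\end{thm}

\begin{proof}[Proof of Theorem \ref{ex}]
The variety is birational to the hypersurface
$$X=\{w^2x_0=x_0^p+\dots+x_m^p\}\subset\BP(1^{m+1},m-1).$$
It is quasi-smooth and $-K_X=\oo_X(1)$. So $X$ is a klt Fano variety, and it is rationally connected \cite{z}. As $X$ is defined over $\Q$, it suffices to disprove stable rationality over one algebraically closed field of characteristic zero.

Take a discrete valuation ring of characteristic zero with residue field $\overline\F_p$, containing an element $\varpi$ with $\varpi^{2p}=p$. Put
$$\phi=\frac{(x_0+\dots+x_m)^p-x_0^p-\dots-x_m^p}p\in\Z[x_0,\dots,x_m].$$
The substitution $w=\varpi^pv$, $x_m=\varpi^2z-x_0-\dots-x_{m-1}$ turns the equation of $X$ into
$$z^p=s,\qquad s=v^2x_0+\phi.$$
This defines a flat projective model. Its special fibre $X_0$ is the inseparable cover $z^p=s$ of
$$\BP=\{x_0+\dots+x_m=0\}\simeq\BP(1^m,m-1).$$
It is integral, since $s$ is not a $p$-th power. Let $Z$ be the complement in $\BP$ of the vertex $x_0=\dots=x_m=0$.

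\emph{Claim: the critical points of $s$ on $Z$ are non-degenerate.}

Since $s$ has degree $p$, we may work on the hyperplane $H=\{\sum x_i=0\}$ in the affine space with coordinates $(v,x_0,\dots,x_m)$. A point of $H$ is critical for $s|_H$ exactly when, for some $c$,
$$vx_0=0,\qquad x_0^{p-1}-v^2=x_1^{p-1}=\dots=x_m^{p-1}=c.$$
If $c=0$, the point is the origin. Otherwise $x_1,\dots,x_m$ are non-zero and exactly one of $v,x_0$ vanishes. The Hessian matrix of $s$ in the ambient space is then
$$\begin{pmatrix}2x_0&2v\\2v&x_0^{p-2}\end{pmatrix}\oplus\operatorname{diag}(x_1^{p-2},\dots,x_m^{p-2}),$$
which is invertible. As $2(m-1)=-1$ in $\F_p$, it sends the Euler vector $\epsilon=((m-1)v,x_0,\dots,x_m)$ to $(0,c,\dots,c)$. So $H=\epsilon^\perp$, and the Hessian is non-degenerate on $H/\langle\epsilon\rangle$, which is the tangent space of $Z$. The claim is proved.

The weights of $\BP$ add up to $p$, so $\omega_Z\otimes\oo(p)$ is trivial. Theorem \ref{cover} gives a resolution of the part of $X_0$ over $Z$, and a non-zero regular $(m-1)$-form $\eta$ on it.

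One point of $X_0$ lies over the vertex. Near it, $X_0$ is the quotient of the hypersurface $z^p=x_0+\phi$, which is smooth at the origin, by the scalar action of $\mu_{m-1}$. Blow up the origin and take the quotient. This resolves the point, with exceptional divisor $\BP^{m-1}$. The pull-back of $\eta$ to the smooth hypersurface extends over the origin, so it is regular on the blow-up. The quotient map is tamely ramified, and hence $\eta$ is regular along the exceptional divisor.

We have obtained a universally $\mathrm{CH}_0$-trivial resolution of $X_0$ with a non-zero regular $(m-1)$-form. By Theorem \ref{spec}, $X$ is not stably rational.
\end{proof}

\end{document}
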